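\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\qed}{\nopagebreak\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\noi}{\noindent}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Xc}{{\cal X}}
\newcommand{\ov}{\overline}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Pois}{{\rm Pois}}
\newcommand{\Thin}{{\rm Thin}}
\newcommand{\Dc}{D_{\rm c}}

\begin{document}

\title{Branching-annihilating random walks have a\\ unique critical jump rate}
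\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noi
We consider particles on $\Z^d$ that jump, split in two, and annihilate in
pairs at a finite rate when they share a site. Coalescence and spontaneous
deaths may be added. The phase diagram of this model is drawn in the physics
literature with a single transition line, although no coupling is known that
compares different jump rates. We prove that the survival probability of one
particle, the expected population size, and the equilibrium density are
nondecreasing in the jump rates, on any abelian group. In particular, there is
exactly one critical jump rate in each dimension. We determine its asymptotics
for weak and strong annihilation, confirming predictions of Cardy and
T\"auber, of Canet, Chat\'e and Delamotte, and of Benitez and Wschebor. The
comparison rests on the duality and Poissonization relations of Athreya and
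Swart.
\end{abstract}

\noi
{\it MSC 2020.} Primary: 60K35; Secondary: 82C22, 60E15, 92D25.\\
{\it Keywords.} Branching-annihilating random walk, phase diagram, migration
rate, Poissonization, duality, thinning.

\tableofcontents

\section{Results}

\subsection{Introduction}

Let particles on $\Z^d$ jump to each neighboring site at rate $D$ and split in
two at rate $b$, and let each pair on the same site annihilate at rate $2a$.
This system, $A\to2A$, $2A\to\emptyset$, is one of the standard models of a
transition between an active and an absorbing phase. Cardy and T\"auber
\cite{CT98} predicted that for small $a/D$, the transition takes place at $b$
of order $a^2/D$ when $d=1$ and at $b\approx De^{-4\pi D/a}$ when $d=2$, and
that it is absent when $d\geq3$. Canet, Chat\'e and Delamotte \cite{CCD04}
found that an absorbing phase does appear in dimensions $d\geq3$ once $a/D$
exceeds a threshold, and Benitez and Wschebor \cite{BW13} calculated its
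value. These works are not rigorous. All of them describe a single transition
line.

That there is only one transition is not obvious. Bramson and Gray
\cite{BG85}, who studied a version of the model with instantaneous
annihilation, proved survival at one end of the parameter range and extinction
at the other, but had no comparison between intermediate values. Results for
extreme parameters are still typical for such systems; see \cite{BCCGO} for a
recent example. For the model above, Athreya and Swart \cite{AS12} removed a
large part of the difficulty. They showed that it is a thinning of a system in
which particles coalesce and die instead of annihilating. The latter system is
monotone, so it follows that survival is monotone in~$a$.

The jump rate is a different matter. Faster motion separates relatives, but it
also brings together particles that would otherwise never have met. Even
without annihilation, there is no pathwise comparison between two jump rates,
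and for general initial states the survival probability is not monotone in $D$
(see Section~\ref{S:discus}). As far as we know, it has been open in every
dimension whether a system that survives at one jump rate also survives at all
higher ones, both for the annihilating model and for the logistic branching
random walk of \cite{AS05}.

In this paper we prove that it does. We use two relations from \cite{AS12} at
the same time. Poissonization describes the past of the process by a
nonnegative random field, and duality describes its future by another one.
Together, they express the extinction probability as the expectation of a
\emph{convex} function of either field. Extra migration replaces a field by an
average of its translates, and this can only lower a convex function. With the
critical jump rate thus well-defined, we locate it asymptotically at both ends
of the phase diagram.

Section~\ref{S:defs} introduces the processes and Section~\ref{S:DPT} lists
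what we need from \cite{AS12}. The theorems are stated in
Section~\ref{S:results} and discussed in Section~\ref{S:discus}. All proofs
are in Section~\ref{S:proofs}.

\subsection{Definition of the models}\label{S:defs}

Let $\La$ be a finite or countable abelian group. By \emph{jump rates} we mean
a summable function $q:\La\setminus\{0\}\to[0,\infty)$ whose support generates
$\La$. We put $q^\dagger(k):=q(-k)$. For functions on $\La$ we write
$|x|:=\sum_i|x(i)|$, $\langle v,\psi\rangle:=\sum_iv(i)\psi(i)$ and
$(T_kx)(i):=x(i-k)$, and $\de_i$ is the indicator function of $i$.\medskip

\noi
{\em Particle systems.} Fix rates $a,c,\mu\geq0$ and $b>0$ with $a+c>0$. The
\emph{$(q,a,b,c,\mu)$-process} is the Markov process $X$ in $\N^\La$ with
generator
\begin{equation}\label{Gdef}
\begin{split}
Gf(x):={}&\sum_{i,k}q(k)x(i)\{f(x+\de_{i+k}-\de_i)-f(x)\}
+b\sum_ix(i)\{f(x+\de_i)-f(x)\}\\
&+a\sum_ix(i)(x(i)-1)\{f(x-2\de_i)-f(x)\}\\
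&+\sum_i\big(c\,x(i)(x(i)-1)+\mu x(i)\big)\{f(x-\de_i)-f(x)\}.
\end{split}
\end{equation}
Thus $c$ governs coalescence and $\mu$ is a death rate. The model of the
introduction has $c=\mu=0$. We write $\P^x$ for the law of the process started
in $x$. The process \emph{survives} if $\P^{\de_0}[X_t\neq0\ \forall t\geq0]>0$,
and \emph{dies out} otherwise. Throughout,
\begin{equation}\label{param}
r:=a+c,\qquad\al:=a/r,\qquad s:=(1+\al)b,\qquad m:=\al b+\mu,\qquad
\kappa:=b/r.
\end{equation}
We denote by $\ov X$ the $(q,0,s,r,m)$-process, which has no
annihilation.\medskip

\noi
{\em Wright-Fisher diffusions.} The \emph{$q$-diffusion} is the
$[0,1]^\La$-valued solution $\Xc$ of
\begin{equation}\label{sde}
\begin{split}
\di\Xc_t(i)={}&\sum_kq(k)\big(\Xc_t(i-k)-\Xc_t(i)\big)\di t
+\big(s\Xc_t(i)(1-\Xc_t(i))-m\Xc_t(i)\big)\di t\\
&+\sqrt{2r\Xc_t(i)(1-\Xc_t(i))}\,\di B_t(i),
\end{split}
\end{equation}
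where the $B(i)$ are independent Brownian motions. This is the stepping stone
model with selection and mutation \cite{SU86}.

\subsection{Duality, Poissonization, and thinning}\label{S:DPT}

We write $\phi^x:=\prod_i\phi(i)^{x(i)}$, with $0^0:=1$. For a possibly random
$v\geq0$, let $\Pois(v)$ be a configuration whose coordinates, given $v$, are
independent and Poisson with means $v(i)$. Let $\Thin_p(x)$ be obtained from
$x$ by keeping each particle independently with probability $p$. The next
proposition collects Propositions~1 and~2, Corollary~3 and Theorem~5 of
\cite{AS12}.

\begin{proposition}{\bf(Relations of Athreya and Swart)}\label{P:AS}
Let $X$ be the $(q,a,b,c,\mu)$-process, $\Xc$ the $q$-diffusion, and
$\Xc^\dagger$ a $q^\dagger$-diffusion independent of $X$.\smallskip

\noi{\bf(a)} If $|X_0|<\infty$, or if $|\Xc^\dagger_0|<\infty$ and $X_0$ is
Poisson with constant intensity, then
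\[
\E\big[(1-(1+\al)\Xc^\dagger_0)^{X_t}\big]
=\E\big[(1-(1+\al)\Xc^\dagger_t)^{X_0}\big]\qquad(t\geq0).
\]
{\bf(b)} If $X_t$ has the law of $\Pois(\kappa\Xc_t)$ for $t=0$, then it does
for all $t\geq0$.\smallskip

\noi{\bf(c)} If $X_t$ has the law of $\Thin_{1/(1+\al)}(\ov X_t)$ for $t=0$,
then it does for all $t\geq0$.\smallskip

\noi{\bf(d)} If $\La$ is infinite, then there is an invariant law $\ov\nu_q$
to which $X_t$ converges in law for each translation invariant initial law that
gives no mass to the empty configuration.
\end{proposition}

\noi
We also use that $|X_t|$ is dominated by a Yule process. In particular, its
moments are bounded on compact time intervals when $|X_0|$ has all moments
\cite[Prop.~6]{AS12}.

\subsection{Main results}\label{S:results}

Our first theorem says that letting the particles make additional jumps
independently of each other is at least as good as letting the whole
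configuration make these jumps together.

\begin{theorem}{\bf(Comparison of jump rates)}\label{T:comp}
Let $q\leq q'$ be jump rates. Let $X$ and $X'$ be the $(q,a,b,c,\mu)$- and
$(q',a,b,c,\mu)$-processes. Assume that both start in $\de_0$, or that both
start in $\Pois(\kappa\phi)$ for some $\phi\in[0,1]^\La$ with $|\phi|<\infty$.
Let $\xi$ be a random walk with rates $q'-q$, started in $0$ and independent of
$X$. Then
\begin{equation}\label{comp}
\E\big[(1-\psi)^{X'_t}\big]\leq\E\big[(1-\psi)^{T_{\xi_t}X_t}\big]
\qquad\big(t\geq0,\ \psi\in[0,1+\al]^\La\big).
\end{equation}
In particular,
\begin{equation}\label{comp2}
\P[X'_t\neq0]\geq\P[X_t\neq0]\quad\mbox{and}\quad
\E\big[|X'_t|\big]\geq\E\big[|X_t|\big]\qquad(t\geq0).
\end{equation}
\end{theorem}

\noi
On a finite group, such as a torus, (\ref{comp2}) shows that the extinction
time is stochastically increasing in the jump rates. On an infinite group we
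can also compare equilibria.

\begin{corollary}{\bf(Comparison of invariant laws)}\label{C:equi}
Let $\La$ be infinite and $q\leq q'$. Then
\[
\int\ov\nu_{q'}(\di x)(1-\psi)^x\leq\int\ov\nu_q(\di x)(1-\psi)^x
\]
for all finitely supported $\psi\in[0,1]^\La$. In particular, the density
$\int\ov\nu_q(\di x)x(0)$ is nondecreasing in $q$.
\end{corollary}

For the remaining results, let $\La=\Z^d$ and $q(k):=D1_{\{|k|=1\}}$ with
$D>0$. We assume that $0<m<s$, which means that $b>\mu$ and $a+\mu>0$. Put
\[
\beta:=\frac ms,\qquad\om:=\frac{\beta}{1-\beta},\qquad
I_d:=\int_0^\infty p_t(0)\,\di t,
\]
where $p_t$ is the transition function of the walk that jumps to each neighbor
at rate one. We have $I_d<\infty$ if and only if $d\geq3$, and
$I_3\approx0.2527$.

\begin{theorem}{\bf(Uniqueness of the transition)}\label{T:crit}
For each $d\geq1$, there is a $\Dc=\Dc(r,s,m)\in(0,\infty)$ such that the
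process dies out for $D<\Dc$ and survives for $D>\Dc$. The function $\Dc$ is
homogeneous of degree one and nondecreasing in $r$. Moreover,
\begin{equation}\label{bounds}
\Dc\geq\Big(2d\sum_{n\geq1}\frac{s^{n-1}}{\prod_{k=0}^{n-1}(m+rk)}\Big)^{-1},
\qquad\mbox{and}\qquad\Dc\leq2\om I_d\,r\quad\mbox{if }d\geq3.
\end{equation}
\end{theorem}

\begin{theorem}{\bf(Location of the transition)}\label{T:asym}
Fix $\beta\in(0,1)$.\smallskip

\noi{\bf(a)} As $r/s\to\infty$,
\[
\Dc\asymp\frac{r^2}{s}\quad(d=1),\qquad
\Dc\sim\frac{\om}{4\pi}\,r\log\frac rs\quad(d=2),\qquad
\Dc\sim\om I_d\,r\quad(d\geq3),
\]
where $\asymp$ means that the ratio stays bounded away from zero and
infinity.\smallskip

\noi{\bf(b)} As $r/s\to0$, in every dimension,
$\displaystyle\ \frac rs\log\frac{s}{\Dc}\to1-\beta+\beta\log\beta$.
\end{theorem}

\noi
For the model $A\to2A$, $2A\to\emptyset$ we have $r=a$, $s=2b$, $m=b$ and
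$\om=1$. In dimensions one and two, part~(a) gives the transition lines of
\cite{CT98}, including the constant $4\pi$. In dimensions $d\geq3$, it shows
that for small $b$ the process dies out if $a/D>1/I_d$ and survives if
$a/D<1/I_d$. This is the threshold of \cite{CCD04,BW13}. By (\ref{bounds}), the
process survives for \emph{all} $b>0$ if $a/D<1/(2I_d)$, in agreement with
\cite{CT98}. Part~(b) becomes $\log(b/\Dc)\sim(1-\log2)b/a$.

\subsection{Discussion and outline}\label{S:discus}

Some restriction on the initial law is needed in Theorem~\ref{T:comp}. Take
$a>0$ and $\mu=0$, and start with two particles on neighboring sites of $\Z^d$.
Then $\P[X_t=0]\sim2aDt^2$ as $t\to0$, which increases with $D$.

The idea of comparing extra motion with a random shift of the whole system, by
means of Jensen's inequality, is due to Junk \cite{Jun20}. He used it for
directed polymers, the parabolic Anderson model and branching random walks in a
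random environment, where the equations are linear and the particles do not
interact. For interacting particles, the convexity has to come from somewhere
else. The function $x\mapsto(1-\psi)^x$ even changes sign when $\psi>1$, but its
average over $\Pois(v)$ is the convex function $e^{-\langle v,\psi\rangle}$ of
$v$. Proposition~\ref{P:AS}~(b) allows us to take this average at every
intermediate time. Earlier comparison results for interacting diffusions vary
the noise at fixed migration \cite{CFG96}, or bound the system by its
mean-field version \cite{HW07}.

Once the thinning relation is available, the estimates on $\Dc$ use established
methods. The upper bound in (\ref{bounds}) is a second moment argument in the
manner of \cite{HL81,Gri83}. Theorem~\ref{T:asym}~(a) combines a block
construction with an approximation by branching Brownian motion, as in
\cite{DN94,DZ07,CDP13}. Those papers treat other models, so we give the proofs.

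Several questions remain open. For $c=\mu=0$, we have monotonicity in $D$ and
in $a$, but we have not proved monotonicity in $b$ at fixed $a$ and $D$. It
would imply that the factor $2$ in (\ref{bounds}) can be removed for this
model. We say nothing about $D=\Dc$, and we do not identify a constant in
dimension one. Finally, our argument needs Poissonization. It does not apply to
systems with at most one particle per site, such as the model of \cite{BG85} or
the contact process with stirring.

Theorem~\ref{T:comp} and Corollary~\ref{C:equi} are proved in
Section~\ref{S:comp}. Sections~\ref{S:noann}--\ref{S:surv} contain estimates
for the process without annihilation, from which Theorems~\ref{T:crit} and
\ref{T:asym} are derived in Section~\ref{S:final}.

\section{Proofs}\label{S:proofs}

\subsection{Comparison of jump rates}\label{S:comp}

Put $\rho:=q'-q$. For bounded functions $f$ of finite configurations, define
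\[
Hf(x):=\sum_k\rho(k)\Big(\sum_ix(i)\{f(x+\de_{i+k}-\de_i)-f(x)\}
-\{f(T_kx)-f(x)\}\Big).
\]
This is the generator of independent jumps minus the generator of common jumps.

\begin{lemma}{\bf(Convexity)}\label{L:conv}
Let $v\in[0,\infty)^\La$ satisfy $|v|<\infty$, let $\psi\in[0,2]^\La$, and put
$f_\psi(x):=(1-\psi)^x$. Then $\E[Hf_\psi(\Pois(v))]\leq0$.
\end{lemma}
{\bf Proof} Write $Y:=\Pois(v)$ and $z_k:=\sum_iv(i)\psi(i+k)$. Then
$\E[f_\psi(T_kY)]=e^{-z_k}$. Since $\E[Y(i)F(Y)]=v(i)\E[F(Y+\de_i)]$ for bounded
$F$, we have
\[
\sum_i\E\big[Y(i)\{f_\psi(Y+\de_{i+k}-\de_i)-f_\psi(Y)\}\big]
=\sum_iv(i)\big(\psi(i)-\psi(i+k)\big)e^{-z_0}=(z_0-z_k)e^{-z_0}.
\]
Therefore
\[
\E[Hf_\psi(Y)]=\sum_k\rho(k)\big(e^{-z_0}-(z_k-z_0)e^{-z_0}-e^{-z_k}\big).
\]
Each term is nonpositive, because $z\mapsto e^{-z}$ lies above its tangent at
$z_0$.\qed

\noi
{\bf Proof of Theorem~\ref{T:comp}} We first treat the Poisson initial law. Let
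$G$ and $G'$ be the generators of $X$ and $X'$. Since $G$ commutes with
translations, $T_{\xi_t}X_t$ is a Markov chain with generator
$\tilde Gf:=Gf+\sum_k\rho(k)(f\circ T_k-f)$, and $G'-\tilde G=H$. For finite
$x$, put
\[
g_t(x):=\E^x\big[f_\psi(T_{\xi_t}X_t)\big].
\]
Then $|g_t|\leq1$, and $g$ solves the backward equation
$\partial_tg_t=\tilde Gg_t$. Both $G'g_t(x)$ and $\tilde Gg_t(x)$ are bounded by
a constant times $1+|x|^2$, and $|X'_u|$ has locally bounded moments. We may
therefore apply Dynkin's formula to $g_{t-u}(X'_u)$, which gives
\begin{equation}\label{duh}
\E\big[f_\psi(X'_t)\big]-\E\big[f_\psi(T_{\xi_t}X_t)\big]
=\int_0^t\E\big[Hg_{t-u}(X'_u)\big]\di u.
\end{equation}

We now rewrite both $g_{t-u}$ and $X'_u$. Given $\xi_{t-u}$, run the
$q^\dagger$-diffusion for time $t-u$ from the initial state
$\psi(\,\cdot+\xi_{t-u})/(1+\al)$, and let $\Psi\in[0,2]^\La$ be $1+\al$ times
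the result. By Proposition~\ref{P:AS}~(a),
\[
g_{t-u}(x)=\E\big[f_\Psi(x)\big]\qquad(|x|<\infty).
\]
By Proposition~\ref{P:AS}~(b), $X'_u$ has the law of $\Pois(V)$, where
$V/\kappa$ is the $q'$-diffusion at time $u$, started in $\phi$. We take this
Poisson configuration and $V$ independent of $\Psi$. Note that
$\E[|V|]=\E[|X'_u|]<\infty$, and that $|Hf_\Psi(x)|\leq2|\rho|(1+|x|)$. Hence
Fubini's theorem yields
\[
\E\big[Hg_{t-u}(X'_u)\big]
=\E\Big[\E\big[Hf_\Psi(\Pois(V))\,\big|\,V,\Psi\big]\Big],
\]
which is nonpositive by Lemma~\ref{L:conv}. By (\ref{duh}), this proves
(\ref{comp}).

To treat a single initial particle, take $\phi=\eps\de_0$. The initial state is
then empty with probability $1-\kappa\eps+O(\eps^2)$, in which case both sides
of (\ref{comp}) equal one, and it is $\de_0$ with probability
$\kappa\eps+O(\eps^2)$. Comparing terms of order $\eps$ gives (\ref{comp}) for
the initial state $\de_0$.

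For constant $\psi=1-z$, the shift plays no role and we obtain
\begin{equation}\label{gen}
\E\big[z^{|X'_t|}\big]\leq\E\big[z^{|X_t|}\big]\qquad(-\al\leq z\leq1).
\end{equation}
Setting $z=0$ gives the first inequality in (\ref{comp2}). The second follows
from $(1-z^n)/(1-z)\uparrow n$ as $z\uparrow1$.\qed

\noi
{\bf Proof of Corollary~\ref{C:equi}} Start $X$ in a Poisson configuration with
constant intensity $\kappa$. Start $\Xc^\dagger$ in $\psi/(1+\al)$, and let
$X^\dagger$ be the $(q^\dagger,a,b,c,\mu)$-process started in
$\Pois(\kappa\Xc^\dagger_0)$. Parts~(a) and~(b) of Proposition~\ref{P:AS} give
\[
\E\big[(1-\psi)^{X_t}\big]=\E\big[e^{-\kappa(1+\al)|\Xc^\dagger_t|}\big]
=\E\big[(-\al)^{|X^\dagger_t|}\big].
\]
By (\ref{gen}), the right-hand side is nonincreasing in $q$. The first claim
follows by letting $t\to\infty$, using Proposition~\ref{P:AS}~(d). For the
second, take $\psi=\eps\de_0$ and use that $(1-(1-\eps)^n)/\eps\uparrow n$ as
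$\eps\downarrow0$.\qed

\subsection{Systems without annihilation}\label{S:noann}

From now on, $\La=\Z^d$ and $q(k)=D1_{\{|k|=1\}}$. Applying
Proposition~\ref{P:AS}~(c) with $\ov X_0=\de_0$, we find that
\[
\frac{1}{1+\al}\P^{\de_0}[X_t\neq0]
=\E^{\de_0}\Big[1-\Big(\frac{\al}{1+\al}\Big)^{|\ov X_t|}\Big].
\]
On the event $\ov X_t\neq0$, the integrand lies between $1/(1+\al)$ and $1$.
Thus $X$ survives if and only if $\ov X$ does, and it suffices to study $\ov X$.
After a change of time scale, we may and do assume that
\[s=1,\qquad m=\beta\in(0,1).
\]

\noi
{\em Labeled construction.} Let individuals give birth at rate one and die at
rate $\beta$. A child starts at the position of its parent, and given the
genealogical forest, all individuals move as independent random walks. Each
pair has an independent Poisson clock of rate $2r$ that runs while the two share
a site. The initial individuals are \emph{active}, and a child is born active if
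its parent is active. When the clock of two active individuals rings, the
younger one becomes inactive, with ties broken in a fixed way. The living
active individuals form the process $\ov X$.\medskip

\noi
{\em Pruning.} If we delete particles during the evolution, by any rule that
depends on the past, then the resulting process can be coupled to lie below
$\ov X$. Indeed, color the particles black, and recolor them white instead of
deleting them. Let children inherit the color of their parent, and let a
black-white pair coalesce into a black particle. The black particles then form
the pruned process, and all particles together form $\ov X$. In the same way,
$\ov X$ is stochastically decreasing in $r$; see \cite[Lemma~7]{AS12}.\medskip

\noi
{\em Subadditivity.} Put $h_t(x):=\E^x[|\ov X_t|]$ and $N(t):=h_t(\de_0)$.
Proposition~\ref{P:AS}~(a), applied to $\ov X$, shows that
$\E^x[1-z^{|\ov X_t|}]=\E[1-(1-\Xc^\dagger_t)^x]$ when
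$\Xc^\dagger_0\equiv1-z\in[0,1]$. The right-hand side is nondecreasing and
subadditive in $x$. Dividing by $1-z$ and letting $z\uparrow1$, we get
\begin{equation}\label{subadd}
h_t(x)\leq h_t(x+y)\leq h_t(x)+|y|N(t).
\end{equation}

\noi
{\em A pair of particles.} Consider two independent walks started at the same
site, with a clock as above. Let $\ell(t)$ be the expected number of rings up to
time $t$, and let $\ga(t)$ be the probability that there is none. The difference
of the walks has transition function $p_{2Dt}$, so
\begin{equation}\label{ell}
\ell(t)=\frac rD\int_0^{2Dt}p_u(0)\,\di u,\qquad\mbox{where}\quad
p_u(0)\sim(4\pi u)^{-d/2}\quad(u\to\infty).
\end{equation}
Decomposing at the last ring gives $1=\ga(t)+\int_0^t\ga(t-u)\,\ell(\di u)$.
Using this at the times $t$ and $2t$, together with the fact that $\ga$ is
nonincreasing, we obtain
\begin{equation}\label{gam}
\frac{1-(\ell(2t)-\ell(t))}{1+\ell(t)}\leq\ga(t)\leq\frac1{1+\ell(t)}.
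\end{equation}

\subsection{Extinction}\label{S:ext}

\begin{lemma}{\bf(Slow motion)}\label{L:slow}
Let $M:=\sum_{n\geq1}\prod_{k=0}^{n-1}(\beta+rk)^{-1}$. If $2dDM<1$, then
$\ov X$ dies out.
\end{lemma}
{\bf Proof} Let $L$ be the generator of the birth-and-death chain that jumps
from $n$ up at rate $\la_n:=n$ and down at rate $\mu_n:=n(\beta+r(n-1))$. Let
$N_0(t)$ be its mean at time $t$ when started in $1$. The chain is a.s.\
absorbed in $0$, and the expected time it spends in $n\geq1$ is
$\la_1\cdots\la_{n-1}/(\mu_1\cdots\mu_n)$. Hence
$\int_0^\infty N_0(t)\,\di t=M$.

Put $g_t(n):=h_t(n\de_0)$. By the backward equation and (\ref{subadd}),
\[
\partial_tg_t(n)=Lg_t(n)+Dn\sum_{|k|=1}\big\{h_t((n-1)\de_0+\de_k)-h_t(n\de_0)\big\}
\leq Lg_t(n)+2dDnN(t).
\]
Dynkin's formula for the chain now gives
$N(t)\leq N_0(t)+2dD\int_0^tN_0(u)N(t-u)\,\di u$. Integrating, we see that
$\int_0^TN(t)\,\di t\leq M/(1-2dDM)$ for all $T$. Since
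$\P^{\de_0}[\ov X_t\neq0]$ is nonincreasing and at most $N(t)$, it tends to
zero.\qed

\begin{lemma}{\bf(Coalescence of siblings)}\label{L:sib}
Let $(r_n,D_n)$ be parameters for which $\ell_n(t)\to y\in[0,\infty]$ for each
$t>0$. If $y>1/\om$, then $\ov X$ dies out for all large $n$.
\end{lemma}
{\bf Proof} Put $N_2(t):=h_t(2\de_0)$. By the backward equation and translation
invariance, $N'=N_2-(1+\beta)N$. Since $N_2\geq N$, it follows that
$N(t-\tau)\leq e^{\beta\tau}N(t)$ for $0\leq\tau\leq t$.

Start the labeled construction in $2\de_0$. The probability that both initial
individuals are alive and active at time $\tau$ is at most $\ga(\tau)$, and the
expected number of births up to time $\tau$ is at most $2(e^\tau-1)$. Therefore
$N_2(\tau)\leq\ga(\tau)+2e^\tau-1$. By the Markov property and (\ref{subadd}),
$N_2(t)\leq N_2(\tau)N(t-\tau)$, so
\[
N'(t)\leq\Big(e^{\beta\tau}\big(\ga(\tau)+2e^\tau-1\big)-1-\beta\Big)N(t)
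\qquad(t\geq\tau).
\]
By (\ref{gam}), $\limsup_n\ga_n(\tau)\leq1/(1+y)<\beta$ for each $\tau>0$. If we
fix $\tau$ small enough, then the factor in front of $N(t)$ is negative for all
large $n$, and $N(t)\to0$.\qed

\subsection{Survival}\label{S:surv}

\begin{lemma}{\bf(Second moment bound)}\label{L:L2}
If $d\geq3$ and $D>2\om I_dr$, then $\ov X$ survives.
\end{lemma}
{\bf Proof} Put $y:=\ell(\infty)=rI_d/D$. By (\ref{gam}), the clock of two walks
started together rings at some time with probability $F:=y/(1+y)$. Let
$\theta:=1/(1+F)$. We attach a weight to each particle of $\ov X$, starting with
one particle of weight one. When a particle of weight $w$ splits, both resulting
particles get weight $\theta w$. When two particles coalesce, their weights are
added. Between these events, each weight evolves as
$\dot w=-(2\theta-1-\beta)w$. The generator applied to the $k$-th power of the
total weight $W_t$ is at most a constant times this power, so $W_t$ has all
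moments. By the choice of the drift, it is a martingale with mean one.

Let $U(t)$ be the expected sum of the squared weights. Let $V_t(x)$ be the
expected sum of $ww'$ over all ordered pairs of distinct particles whose
positions differ by $x$. Then $\E[W_t^2]=U(t)+\sum_xV_t(x)$. Writing $\Delta$ for
the discrete Laplacian, we have $U(0)=1$, $V_0=0$, and
\[
U'=(2\theta^2-4\theta+1+\beta)U+2rV_t(0),\qquad
\partial_tV_t=2D\Delta V_t-2rV_t(0)\de_0+2\theta^2U(t)\de_0.
\]
The second equation describes mass that enters at the origin at rate
$2\theta^2U(t)$, moves like the difference of two walks, and is killed at the
first ring. Hence
\[
\sum_xV_t(x)\leq2\theta^2\int_0^tU(u)\,\di u\quad\mbox{and}\quad
\int_0^t2rV_u(0)\,\di u\leq2\theta^2F\int_0^tU(u)\,\di u.
\]
Inserting the last estimate into the equation for $U$, we find that
\[
U(t)\leq1+\big(2(1+F)\theta^2-4\theta+1+\beta\big)\int_0^tU(u)\,\di u
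=1-\Big(\frac1{1+2y}-\beta\Big)\int_0^tU(u)\,\di u.
\]
Our assumption says that $1/(1+2y)>\beta$. Thus $U\leq1$ and
$\int_0^\infty U(u)\,\di u<\infty$, so $\sup_t\E[W_t^2]<\infty$. The claim
follows from $\P[\ov X_t\neq0]\geq1/\E[W_t^2]$.\qed

\noi
For the other two survival results we use a block construction. Fix $p_0<1$
such that oriented site percolation in $1+1$ dimensions with parameter $p_0$
percolates.

\begin{lemma}{\bf(Block criterion)}\label{L:block}
Let $T>0$, let $Q\subset\Z^d$ be finite, and let $w\in\Z^d$ be such that the sets
$Q+2jw$ $(j\in\Z)$ are disjoint. Fix a nonempty collection of nonzero finite
configurations on $Q$, called seeds. Assume that for each seed, the process
started in it has a pruning that stays in $Q$ and that, with probability at
least $p_0$, contains at time $T$ both the translate of a seed by $w$ and the
translate of a seed by $-w$. Then $\ov X$ survives.
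\end{lemma}
{\bf Proof} With positive probability, the process started in $\de_0$ contains a
seed at time one, so we may start in a seed. Call $(j,k)$, with $j+k$ even,
occupied if at time $kT$ the pruned process contains the translate of a seed by
$jw$. At time $kT$, keep one such translate for each occupied $(j,k)$, delete all
other particles, and apply the given prunings during $[kT,(k+1)T]$. These take
place in disjoint sets, so given the past they are independent. Each of them
makes both $(j-1,k+1)$ and $(j+1,k+1)$ occupied with probability at least $p_0$.
The occupied points therefore dominate the cluster of the origin in oriented
percolation.\qed

\begin{lemma}{\bf(Fast motion)}\label{L:fast}
Let $(r_n,D_n)$ be parameters for which $D_n\to\infty$ and $\ell_n(t)\to y$ for
each $t>0$. If $y<1/\om$, then $\ov X$ survives for all large $n$.
\end{lemma}
{\bf Proof} Put $\ga:=1/(1+y)>\beta$ and $\eps:=(1-p_0)/3$. Choose $\tau_n\to0$
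so slowly that $\ell_n(\tau_n)\to y$. Then $\ga_n(\tau_n)\to\ga$ by (\ref{gam}).
We measure distances in units of $\sigma_n:=\lceil\sqrt{D_n}\rceil$, so that the
walks converge to Brownian motions whose generator is the Laplacian.\smallskip

\noi{\em Step 1: the limiting process.} Choose an integer $L$ such that the
principal Dirichlet eigenvalue $d\pi^2/(4L)^2$ of the cube $Q:=(-2L,2L)^d$ is
less than $\ga-\beta$. Put $B^\pm:=\pm Le_1+(-L/2,L/2)^d$, and let $B$ be the
closure of $B^+\cup B^-$. Consider branching Brownian motion with birth rate
$\ga$ and death rate $\beta$, killed on leaving $Q$. By the choice of $L$, there
is a $T$ such that each particle started in $B$ has on average at least two
descendants in each of $B^+$ and $B^-$ at time $T$. These numbers have uniformly
bounded variances. By Chebyshev's inequality, there is a $K$ such that any $K$
particles in $B$ have, with probability at least $1-\eps$, at least $K$
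descendants in each of $B^+$ and $B^-$.

Given the genealogy, the difference between the positions of two particles at
time $T$ is a nondegenerate Gaussian variable, whose variance does not depend on
the initial positions. Hence there is an $\eta>0$ such that, uniformly in the
initial positions, all mutual distances at time $T$ exceed $\eta$ with
probability at least $1-\eps$.

Call a configuration a seed if it consists of $K$ particles in $B^+\cup B^-$ at
mutual distances greater than $\eta$. Let $E$ be the event that at time $T$ there
is a seed in $B^+$ and a seed in $B^-$, all of whose ancestral paths have stayed
in $Q$. We have shown that $E$ has probability at least $1-2\eps$ for branching
Brownian motion started from any $K$ points of $B$.\smallskip

\noi{\em Step 2: convergence.} Start $\ov X$ in a seed, and prune it by making
individuals inactive when they leave $Q$. We claim that for large $n$, the event
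$E$ has probability at least $p_0=1-3\eps$, uniformly in the seed. By
Lemma~\ref{L:block}, with $w=2L\sigma_ne_1$ in lattice units, this will complete
the proof. By compactness, it suffices to consider sequences of seeds whose
rescaled positions converge.

We use the labeled construction and condition on the forest up to time $T$, which
is finite and whose law does not depend on $n$. To each birth, at time $u$ say,
we attach the \emph{window} $(u,u+\tau_n]$. For large $n$, the windows lie in
$[0,T]$ and contain no births or deaths. Call a child \emph{canceled} if the
clock it shares with its parent rings during its window.

With probability tending to one, there are no rings other than these. Indeed, if
the ancestral lines of two individuals split at time $u$, then the expected
number of rings of their clock in $(u+\tau_n,T]$ is at most
$\ell_n(T)-\ell_n(\tau_n)\to0$. During $(u,u+\tau_n]$, the only such pair that is
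alive consists of the parent and the child of the birth at time $u$. If two
individuals descend from different initial particles, then, since
$p_t(x)\leq p_t(0)$, the expected number of rings after time $\tau_n$ is again at
most $\ell_n(T)-\ell_n(\tau_n)$. By Doob's inequality, the probability that their
lines meet before time $\tau_n$ is $O(\tau_n/\eta^2)$.

Different children are canceled independently, each with probability
$1-\ga_n(\tau_n)\to1-\ga$. These events depend only on the clocks and on the
increments of the walks during the windows. Removing those increments changes the
rescaled paths by an amount that tends to zero in probability. Thus the paths and
the cancellation indicators converge jointly to Brownian paths and independent
Bernoulli variables. In the limit, removing the canceled children and their
descendants leaves the branching Brownian motion of Step~1.

If there are no other rings, then a living individual is active at time $T$
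whenever its ancestral path has stayed in $Q$ and neither it nor any of its
ancestors is canceled. Given the forest and the indicators, the event that such
individuals realize $E$ is an open condition on the paths. By the portmanteau
theorem and Fatou's lemma, the limit inferior of the probability of $E$ is at
least $1-2\eps$, which proves the claim.\qed

\noi
For $0\leq z\leq1-\beta$, define
\[
J(z):=\int_0^z\log\frac1{\beta+u}\,\di u,\qquad\mbox{and put}\quad
J:=J(1-\beta)=1-\beta+\beta\log\beta.
\]

\begin{lemma}{\bf(Large colonies)}\label{L:col}
Let $0<\eps<J$ and $D=e^{-(J-\eps)/r}$. Then $\ov X$ survives for all
sufficiently small $r$.
\end{lemma}
{\bf Proof} Put $\beta':=\beta+2dD$. Let $Z$ be the chain that jumps from $n$ up
at rate $n$ and down at rate $n(\beta'+r(n-1))$. It describes a single site when
all emigrants are deleted. Its scale function has increment
$R_n:=\prod_{k=0}^{n-1}(\beta'+rk)$ between $n$ and $n+1$, with $R_0=1$. Choose
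$0<\de<1-\beta$ with $J(\de)<\eps/4$, and put
\[
n_1:=\lfloor\de/r\rfloor,\qquad n_2:=\lfloor(1-\beta')/r\rfloor,\qquad
T:=e^{(J-\eps/2)/r}.
\]
The sequence $R_n$ decreases on $[0,n_2]$. As $r\to0$, we have
$r\log R_{n_1}\to-J(\de)$ and $r\log R_{n_2-1}\to-J$. This has the following
consequences for small $r$.
\begin{itemize}
\item[(i)] Started in $n_1$, the chain hits $0$ before $n_2$ with probability at
most $n_2R_{n_1}\to0$. Started in $1$, it hits $n_2$ before $0$ with probability
at least $1/n_2$.
\item[(ii)] The mean exit time from $(0,n_2)$ is at most $n_2^2$, since on this
interval the drift is nonnegative and hence $Z_t^2-t$ is a submartingale.
\item[(iii)] Started in $n_2-1$, the chain drops below $n_1$ before hitting $n_2$
with probability at most $R_{n_2-1}/R_{n_1}\leq e^{-(J-\eps/3)/r}$. Downward jumps
from $n_2$ occur at rate at most $n_2$. So, started in $n_2$, the chain drops
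below $n_1$ within time $T$ with probability at most
$n_2Te^{-(J-\eps/3)/r}\to0$.
\end{itemize}
We apply Lemma~\ref{L:block} with $Q=\{0,e_1\}$, $w=e_1$, and the seeds
$n_1\de_0$ and $n_1\de_{e_1}$. By symmetry, it suffices to consider the first
seed. We delete all particles that jump, with one exception: when $e_1$ is empty
and there are $n\geq1$ particles at $0$, a jump from $0$ to $e_1$ is accepted with
probability $1/n$.

The population at $0$ then evolves as $Z$. By (i)--(iii), with probability
tending to one it is positive throughout $[0,T]$ and at least $n_1$ at time $T$.
As long as it is positive, the population at $e_1$ evolves as $Z$ with an extra
jump from $0$ to $1$ at rate $D$. By (i) and (ii), the latter chain reaches $n_2$
in mean time at most $n_2(D^{-1}+n_2^2)=o(T)$. By (iii), it is at least $n_1$ at
time $T$ with probability tending to one.\qed

\subsection{The critical jump rate}\label{S:final}

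\noi
{\bf Proof of Theorem~\ref{T:crit}} Let $\Dc$ be the infimum of all $D>0$ for
which $X$ survives. By Theorem~\ref{T:comp}, $X$ survives for every $D>\Dc$.
Since $X$ survives if and only if $\ov X$ does, $\Dc$ depends only on $(r,s,m)$
and is nondecreasing in $r$. Homogeneity follows by a change of time scale. The
bounds in (\ref{bounds}) are Lemmas~\ref{L:slow} and~\ref{L:L2}, and the first of
them shows that $\Dc>0$. If $r$ is fixed and $D\to\infty$, then $\ell(t)\to0$ by
(\ref{ell}), so Lemma~\ref{L:fast} shows that $\Dc<\infty$.\qed

\noi
{\bf Proof of Theorem~\ref{T:asym}} We continue to assume that $s=1$. For
part~(a), let $r\to\infty$. If $d\geq2$, fix $\la>0$ and put
\[
D:=\la\frac{\om}{4\pi}\,r\log r\quad(d=2),\qquad D:=\la\om I_d\,r\quad(d\geq3).
\]
In both cases, $D\to\infty$ and (\ref{ell}) gives $\ell(t)\to1/(\la\om)$ for each
$t>0$. For large $r$, the process therefore dies out if $\la<1$, by
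Lemma~\ref{L:sib}, and survives if $\la>1$, by Lemma~\ref{L:fast}. This proves
the claim for $d\geq2$.

If $d=1$ and $D\to\infty$, then (\ref{ell}) shows that $\ell(t)$ is asymptotic to
a constant times $r\sqrt{t/D}$. Suppose that $\Dc/r^2\to\infty$ along some
sequence. For $D:=\Dc/2$ we then have $\ell(t)\to0$, so the process survives by
Lemma~\ref{L:fast}, a contradiction. Suppose instead that $\Dc/r^2\to0$ along
some sequence. For $D:=\max\{2\Dc,r\}$ we then have $\ell(t)\to\infty$, so the
process dies out by Lemma~\ref{L:sib}, which is again a contradiction.

For part~(b), let $r\to0$. The largest term in the series $M$ of
Lemma~\ref{L:slow} is $e^{(J+o(1))/r}$, and from the index $\lceil2/r\rceil$ on,
each term is at most half the preceding one. Hence $r\log M\to J$, and
Lemma~\ref{L:slow} gives $\limsup r\log(1/\Dc)\leq J$. Lemma~\ref{L:col} gives
$\liminf r\log(1/\Dc)\geq J$.\qed

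\begin{thebibliography}{BCCGO}

\bibitem[AS05]{AS05}
S.R.~Athreya and J.M.~Swart.
Branching-coalescing particle systems.
{\em Probab.\ Theory Relat.\ Fields} 131 (2005), 376--414.

\bibitem[AS12]{AS12}
S.R.~Athreya and J.M.~Swart.
Systems of branching, annihilating, and coalescing particles.
{\em Electron.\ J.\ Probab.} 17 (2012). arXiv:1203.6477.

\bibitem[BCCGO]{BCCGO}
M.~Birkner, A.~Callegaro, J.~\v Cern\'y, N.~Gantert and P.~Oswald.
Survival and complete convergence for a branching annihilating random walk.
arXiv:2304.09127 (2023).

\bibitem[BG85]{BG85}
M.~Bramson and L.~Gray.
The survival of branching annihilating random walk.
{\em Z.\ Wahrsch.\ Verw.\ Gebiete} 68 (1985), 447--460.

\bibitem[BW13]{BW13}
F.~Benitez and N.~Wschebor.
Branching and annihilating random walks: exact results at low branching rate.
{\em Phys.\ Rev.\ E} 87 (2013), 052132.

\bibitem[CCD04]{CCD04}
L.~Canet, H.~Chat\'e and B.~Delamotte.
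Quantitative phase diagrams of branching and annihilating random walks.
{\em Phys.\ Rev.\ Lett.} 92 (2004), 255703.

\bibitem[CDP13]{CDP13}
J.T.~Cox, R.~Durrett and E.A.~Perkins.
Voter model perturbations and reaction diffusion equations.
{\em Ast\'erisque} 349 (2013).

\bibitem[CFG96]{CFG96}
J.T.~Cox, K.~Fleischmann and A.~Greven.
Comparison of interacting diffusions and an application to their ergodic theory.
{\em Probab.\ Theory Relat.\ Fields} 105 (1996), 513--528.

\bibitem[CT98]{CT98}
J.L.~Cardy and U.C.~T\"auber.
Field theory of branching and annihilating random walks.
{\em J.\ Stat.\ Phys.} 90 (1998), 1--56.

\bibitem[DN94]{DN94}
R.~Durrett and C.~Neuhauser.
Particle systems and reaction-diffusion equations.
{\em Ann.\ Probab.} 22 (1994), 289--333.

\bibitem[DZ07]{DZ07}
R.~Durrett and I.~Z\"ahle.
On the width of hybrid zones.
{\em Stochastic Process.\ Appl.} 117 (2007), 1751--1763.

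\bibitem[Gri83]{Gri83}
D.~Griffeath.
The binary contact path process.
{\em Ann.\ Probab.} 11 (1983), 692--705.

\bibitem[HL81]{HL81}
R.~Holley and T.M.~Liggett.
Generalized potlatch and smoothing processes.
{\em Z.\ Wahrsch.\ Verw.\ Gebiete} 55 (1981), 165--195.

\bibitem[HW07]{HW07}
M.~Hutzenthaler and A.~Wakolbinger.
Ergodic behavior of locally regulated branching populations.
{\em Ann.\ Appl.\ Probab.} 17 (2007), 474--501.

\bibitem[Jun20]{Jun20}
S.~Junk.
Comparison of partition functions in a space-time random environment.
{\em J.\ Stat.\ Phys.} 181 (2020), 95--115.

\bibitem[SU86]{SU86}
T.~Shiga and K.~Uchiyama.
Stationary states and their stability of the stepping stone model involving
mutation and selection.
{\em Probab.\ Theory Relat.\ Fields} 73 (1986), 87--117.

\end{thebibliography}

\end{document}
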